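\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Nil}{Nil}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\begin{document}

\title{Classifying higher ribbon knots by group and meridian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a ribbon $n$--knot, $n\ge3$, whose group has zero first $L^2$--Betti number is determined among all ribbon $n$--knots by its group and meridian. The proof decomposes the group by repeated actions on trees, and shows that none of these splittings contributes to Whitehead torsion.
\end{abstract}

\maketitle

\section{Introduction}

A classical knot is determined by its group and peripheral structure. Waldhausen's proof \cite{W1} cuts the exterior along an incompressible surface, such as a minimal Seifert surface, and continues cutting until only balls remain.

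For an $n$--knot in $S^{n+2}$ the group carries much less information. There are many nontrivial knots with infinite cyclic group, and Levine's unknotting theorem \cite{Le} needs the whole homotopy type of the complement. For \emph{ribbon} knots one may hope for more. Such a knot bounds a disc whose exterior has a 2--dimensional spine, described by a labelled oriented tree (LOT) \cite{H2}, and the recent solution of Whitehead's asphericity problem \cite{Wh} shows that this spine is aspherical.

The group alone is not enough: Suciu \cite{Su} found infinitely many ribbon knots with the group of the trefoil. One must also record the meridian. Winter \cite{Wi} showed that ribbon knots with isomorphic quandles become equivalent after enough trivial 1--handles are added to both, at which point they are no longer spheres.

To classify the knots themselves one needs a substitute for Waldhausen's cutting procedure. Howie \cite{H3} constructed the first cut, a minimal Seifert manifold, when $n\ge3$ and the LOT has diameter at most 3. In this article we carry the procedure to the end, at the level of groups, with no condition on the shape of the tree. We assume instead that the group $G$ shares with classical knot groups the property of being \emph{$L^2$--acyclic}. For a ribbon knot group this means just that $b_1^{(2)}(G)=0$.

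\begin{theorem}\label{main}
Let $k$ and $k'$ be ribbon $n$--knots, where $n\ge3$, and suppose that the group of $k$ is $L^2$--acyclic. Then $k$ and $k'$ are smoothly equivalent if and only if there is an isomorphism between their groups that takes a meridian of $k$ to a meridian of $k'$.
\end{theorem}

\begin{cor}
If two LOTs with $L^2$--acyclic groups determine equivalent ribbon $n$--knots for some $n\ge2$, then they do so for every $n\ge3$.
\end{cor}

The hypothesis holds for knots of fusion number one \cite{DL}, and more generally when the group has a finite reducible presentation without proper powers \cite[Theorem 1.7]{JL}. It holds when the group is a classical knot group or has finitely generated commutator subgroup \cite{Lu}, and it is preserved by connected sums. We know of no ribbon knot for which it fails, but we have not proved that it always holds. In that respect Theorem \ref{main} falls short of a classification of all higher ribbon knots. The case $n=2$ also remains open.

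The obstruction to be overcome lies in the Whitehead group $\Wh(G)$. Its vanishing is likewise among the hypotheses in Conway's work \cite{C} on discs in the 4--ball. Waldhausen \cite{W2} proved that it vanishes for groups built from splittings whose edge groups have regular coherent integral group rings. This covers classical knot groups, free-by-cyclic groups and torsion-free one-relator groups. For a general LOT, however, there is no evident sequence of splittings, and the edge groups in \cite{H3} are already one-relator groups. We therefore have two tasks: to find enough splittings, and to manage without coherence of group rings.

Section \ref{defs} contains definitions and quoted results. In section \ref{reduction} we reduce Theorem \ref{main} to the vanishing of $\Wh(G)$. In section \ref{trees} we show that, for 2--dimensional groups, this vanishing passes through arbitrary splittings. Section \ref{ring} introduces a measure of complexity in the division ring containing $\Q G$, which is used in section \ref{split} to construct the splittings. The proof is completed in section \ref{finish}, and section \ref{more} returns to minimal Seifert manifolds.

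\section{Ribbon knots and their groups}\label{defs}

An \emph{$n$--knot} is a smooth oriented $n$--sphere $k\subset S^{n+2}$. Two knots are \emph{equivalent} if an orientation-preserving diffeomorphism of $S^{n+2}$ carries one to the other, respecting their orientations. Meridians are oriented so as to have linking number $+1$ with the knot.

The knot $k$ is \emph{ribbon} if it bounds a disc $\Delta\subset B^{n+3}$ on which the radial function is Morse, with critical points of index 0 and 1 only. The exterior $W$ of $\Delta$ then has a handle decomposition with handles of index at most 2. The corresponding 2--complex $K$ can be taken to be the presentation complex of a LOT, and each LOT gives a ribbon $n$--knot for every $n\ge2$, with group and meridian independent of $n$ \cite{H2,H3}. We recover $B^{n+3}$ from $W$ by attaching the 2--handle $D^2\times\Delta$ along a meridian, and $k$ is the belt sphere of this handle. For $n\ge2$, general position gives
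$$G=\pi_1(S^{n+2}\setminus k)\cong\pi_1(\partial W)\cong\pi_1(W)\cong\pi_1(K).$$

A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

\begin{theorem}[{\cite[Corollary B]{Wh}}]\label{asph}
A connected subcomplex of a contractible 2--complex is aspherical, and its fundamental group is locally indicable.
\end{theorem}

This applies to $K$, which becomes contractible when a 2--cell is attached along a meridian. Since $\chi(K)=0$, it follows that $b_1^{(2)}(G)=b_2^{(2)}(G)$.

For any locally indicable group $G$, the division closure $\D$ of $\Q G$ in the algebra of operators affiliated to $G$ is a division ring \cite{JLA}. For $L\le G$, let $\D_L$ be the division subring generated by $\Q L$. We need the following properties; see \cite[Section 2.3]{JL}.

\begin{enumerate}
\item[(D1)] $b_i^{(2)}(G)=\dim_\D H_i(G;\D)$.
\item[(D2)] Elements of distinct right cosets of $L$ are left linearly independent over $\D_L$. In particular $\D_L\cap\Q G=\Q L$.
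\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.2]{JL}}]\label{fp}
If $G$ is locally indicable, has cohomological dimension at most 2, and $b_2^{(2)}(G)=0$, then every finitely generated subgroup of $G$ is of type $FP_2$ over $\Z$.
\end{theorem}

Having cohomological dimension at most 2, these subgroups are then of type $FP$. So their cohomology commutes with direct sums of coefficient modules.

\section{Reduction of the problem}\label{reduction}

The following lemma is the usual uniqueness argument for thickenings \cite{Wa}, with some attention to the meridian.

\begin{lemma}\label{thick}
Let $k,k'$ be ribbon $n$--knots, $n\ge3$, with groups $G,G'$. Suppose that an isomorphism $\psi\colon G\to G'$ preserves meridians, and that $\Wh(G)=0$. Then $k$ and $k'$ are equivalent.
\end{lemma}

\begin{proof}
Let $W,W'$ be ribbon disc exteriors, with the orientations and spin structures inherited from $B^{n+3}$. We first embed $W$ in the interior of $W'$, inducing $\psi$ and preserving both structures.

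Embed the union $W_1$ of the 0-- and 1--handles as a neighbourhood of a graph, whose loops are prescribed by $\psi$. Each 1--handle has two possible framings, and we choose the one that preserves the spin structure. The attaching circles of the 2--handles are nullhomotopic in $W'$. Since $\dim W'\ge5$, they bound disjoint embedded discs outside the interior of $W_1$. A circle in $\partial W_1$ has two classes of oriented normal framing, and the spin structure extends over a 2--handle for just one of them. Hence the framings given by the discs are the attaching framings, and the embedding extends to $W$.

Let $C$ be the closure of $W'\setminus W$. Since $\pi_1(\partial W)\cong\pi_1(W)$, van Kampen's theorem gives $\pi_1(C)\cong\pi_1(W')$. So both ends of $C$ have the same fundamental group as $C$. By Theorem \ref{asph} the inclusion $W\to W'$ is a homotopy equivalence, whence $H_*(C,\partial W;\Z G)=0$ by excision, and $H_*(C,\partial W';\Z G)=0$ by duality. Thus $C$ is an $h$--cobordism of dimension at least 6. By the $s$--cobordism theorem it is a product, and we obtain a diffeomorphism $W\to W'$ that induces $\psi$ and preserves orientation and spin structure.

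The image of the meridian circle of $k$ is homotopic in $\partial W'$ to that of $k'$, and so isotopic to it. The framings of the handles $D^2\times\Delta$ and $D^2\times\Delta'$ also correspond, since the spin structures extend over both. After an isotopy, the diffeomorphism therefore extends over these handles, taking cocore to cocore. It preserves the orientations of the ball and of the meridian, and hence that of the cocore. Its restriction to $S^{n+2}$ is the required equivalence.
\end{proof}

\section{Two-dimensional groups and trees}\label{trees}

Call a group $H$ \emph{2--dimensional} if it is the fundamental group of an aspherical simplicial complex $Y$ of dimension at most 2, not necessarily finite. This property passes to subgroups. Let $\Nil(\Z H)$ be the exact category of pairs $(P,\nu)$, where $P$ is a finitely generated projective $\Z H$--module and $\nu$ is a nilpotent endomorphism of $P$.

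\begin{theorem}\label{nil}
If $H$ is 2--dimensional, then $K_0\Nil(\Z H)$ is generated by $(\Z H,0)$.
\end{theorem}

The proof uses coefficient systems on $Y$, as in the description of assembly by Ranicki and Weiss \cite{RW}. Its main step is truncation with respect to a torsion pair \cite{HRS}; compare the use of $t$--structures in \cite{AGH}.

Fix a commutative Noetherian ring $R$. A \emph{cosheaf} $F$ on $Y$ consists of an $R$--module $F(\sigma)$ for each simplex $\sigma$, with compatible maps $F(\sigma)\to F(\tau)$ for the faces $\tau$ of $\sigma$. It is \emph{finite} if $\bigoplus_\sigma F(\sigma)$ is finitely generated. Let $C_*(F)$ be the simplicial chain complex of the universal cover $\tilde Y$ with coefficients in the pullback of $F$. This is a complex of $RH$--modules in degrees $0,1,2$, and is an exact functor of $F$. We write $H_i(F)$ for its homology. For a complex $E$ of cosheaves, $C_*(E)$ denotes the total complex.

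\begin{lemma}\label{tilt}
Every finite cosheaf $F$ has a subcosheaf $F^\circ$ with $H_0(F^\circ)=0$ and $H_2(F/F^\circ)=0$.
\end{lemma}

\begin{proof}
Let $F^\circ$ be maximal among subcosheaves with $H_0=0$. Let $c$ be a 2--cycle of $F/F^\circ$, let $T\subseteq F/F^\circ$ be the smallest subcosheaf containing the coefficients of $c$, and put $V=H_0(T)$.

Each lift $\tilde\sigma$ of a simplex $\sigma$ gives a map $T(\sigma)\to V$, through any vertex of $\tilde\sigma$. The kernel of this map does not depend on the lift, and these kernels form a subcosheaf $T'$ of $T$. The maps combine to a chain map from $C_*(T)$ to the chain complex of $\tilde Y$ with constant coefficients $V$. As $\tilde Y$ is a contractible 2--complex, this chain map kills $c$. Hence the coefficients of $c$ lie in $T'$, so $T'=T$ and $V=0$.

The preimage of $T$ in $F$ therefore has $H_0=0$. By maximality $T=0$, and so $c=0$.
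\end{proof}

\begin{lemma}\label{realise}
Every bounded complex of finitely generated free $RH$--modules is isomorphic, in the derived category, to $C_*(E)$ for some bounded complex $E$ of finite cosheaves.
\end{lemma}

\begin{proof}
Let $P_\sigma$ be the cosheaf with value $R$ on $\sigma$ and its faces, and $0$ elsewhere. These are compact projective generators, and $C_*(P_\sigma)$ is a resolution of $RH$. Thus $C_*$ is the left derived functor of $H_0$, and is left adjoint to the functor that turns an $RH$--module into a local system.

A complex of cosheaves is right orthogonal to all shifts of the cones of the inclusions $P_\tau\to P_\sigma$ precisely when its homology cosheaves are local systems. Since $\tilde Y$ is contractible and finite-dimensional, the adjunction restricts to an equivalence between such complexes and the derived category $D(RH)$. Hence $C_*$ identifies $D(RH)$ with the quotient of the derived category of cosheaves by the localising subcategory generated by these cones.

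By \cite[Theorem 2.1]{N}, when a compactly generated triangulated category is divided by a subcategory generated by compact objects, the corresponding quotient of its compact objects embeds fully faithfully in the result. So the complexes $C_*(E)$ with $E$ compact form, up to isomorphism, a triangulated subcategory of $D(RH)$. It contains $RH$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Suppose that $\nu^r=0$, and put $R=\Z[x]/(x^r)$. Regard $P$ as an $RH$--module, with $x$ acting as $\nu$. The kernel of a surjection from a finitely generated free $RH$--module onto $P$ is again finitely generated and projective over $\Z H$. So $P$ has a resolution by finitely generated free $RH$--modules. Discard the terms above degree 4 and apply Lemma \ref{realise}. We obtain a bounded complex $E$ of finite cosheaves such that the homology of $C_*(E)$ is $P$ in degree 0, and vanishes outside degrees 0 and 4.

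Let $\mathcal H_j$ be the homology cosheaves of $E$, and let $S$ be the preimage of $\mathcal H_2^\circ$ in the cycles of $E_2$. Put
$$E'=(\cdots\to E_4\to E_3\to S),\qquad E''=E/E'.$$
The homology cosheaves of $E'$ are $\mathcal H_2^\circ$ and the $\mathcal H_j$ with $j>2$. Those of $E''$ are $\mathcal H_2/\mathcal H_2^\circ$ and the $\mathcal H_j$ with $j<2$. By Lemma \ref{tilt} and the hyperhomology spectral sequence, $C_*(E')$ has no homology below degree 3, while $C_*(E'')$ has none above degree 3. The long exact sequence now shows that the only homology of $C_*(E'')$ is $P$, in degree 0.

The group $K_0\Nil(\Z H)$ is also the Grothendieck group of those $\Z H[x]$--modules that are killed by a power of $x$ and have finite resolutions by finitely generated projectives \cite[II.7.7--7.8]{We}. Each term of $C_*(E'')$ has the form $\Z H\otimes_\Z M$, with $M$ a finitely generated $R$--module. Such an $M$ has a finite filtration whose quotients are cyclic groups killed by $x$. So each term belongs to this category, and its class is a multiple of $(\Z H,0)$. The class of $(P,\nu)$ is the alternating sum of these classes.
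\end{proof}

\begin{cor}\label{unip}
If $H$ is 2--dimensional, then $\tilde K_0(\Z H)=0$, and $1+\nu$ is trivial in $K_1(\Z H)$ for every $(P,\nu)\in\Nil(\Z H)$.
\end{cor}

\begin{proof}
Both $[P]\in\tilde K_0(\Z H)$ and $[1+\nu]\in K_1(\Z H)$ are additive functions of $(P,\nu)$ that vanish on $(\Z H,0)$.
\end{proof}

Say that a class $\X$ of groups is \emph{closed} if it contains the trivial group, is closed under isomorphisms and subgroups, and satisfies the following conditions.

\begin{enumerate}
\item[(a)] A group lies in $\X$ if all its finitely generated subgroups do.
\item[(b)] A group lies in $\X$ if it acts without inversion on a tree, with all vertex stabilisers in $\X$.
\end{enumerate}

\begin{cor}\label{closed}
The groups all of whose 2--dimensional subgroups have trivial Whitehead group form a closed class.
\end{cor}

\begin{proof}
Condition (a) holds because $\Wh$ commutes with directed unions. For (b) we use the theorems of Waldhausen \cite{W2} and of Farrell and Hsiang \cite{FH}. For $H=A*_CB$ and $H=C\rtimes\Z$ respectively, these give exact sequences
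\begin{gather*}
\Wh(A)\oplus\Wh(B)\oplus\mathcal N\to\Wh(H)\to\tilde K_0(\Z C),\\
\Wh(C)\oplus\mathcal N\to\Wh(H)\to\tilde K_0(\Z C).
\end{gather*}
In each, the image of the nil term $\mathcal N$ is generated by classes $[1+\nu]$ with $(P,\nu)\in\Nil(\Z H)$. By Corollary \ref{unip}, the vanishing of $\Wh$ therefore passes to 2--dimensional amalgams and 2--dimensional extensions by $\Z$. It passes also to 2--dimensional HNN extensions, since an HNN extension is an extension by $\Z$ of a directed union of iterated amalgams of copies of its base. Finally, a group acting on a tree is a directed union of subgroups built from vertex stabilisers by finitely many amalgams and HNN extensions.
\end{proof}

\section{Structure of the division ring}\label{ring}

Let $G$ be locally indicable. We measure the elements of $\D$ by ordinals, using a variant of the complexity of Dicks, Herbera and S\'anchez \cite{DHS}, which is also the basis of \cite{JLA}.

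Write $\oplus$ and $\otimes$ for the natural sum and product of ordinals. On nonzero ordinals both are strictly increasing in each variable. The ordinals below $\omega^\beta$ are closed under $\oplus$, and those below $\omega^{\omega^\beta}$ are closed under $\otimes$.

We define expressions and terms recursively; each has an evident value in $\D$. An \emph{expression} is a finite formal sum of terms. A \emph{term} is a formal product
$$u=q\,f_1^{-1}\cdots f_r^{-1}g\qquad(q\in\Q,\ r\ge0,\ g\in G).$$
We call $g$ the \emph{final letter} of $u$. Each $f_j$ is required to be an expression with nonzero value, at least one of whose terms has final letter 1. The \emph{letters} of $u$ are $g$ and the letters of all the terms of the $f_j$. The \emph{weight} of a term and the \emph{complexity} of an expression are
$$w(u)=\bigotimes_{j=1}^r\omega^{\omega^{c(f_j)}},\qquad c(u_1+\dots+u_s)=\bigoplus_{j=1}^s w(u_j).$$
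Every weight is a power of $\omega$, and the terms of weight 1 are the monomials $qg$.

Conjugating all the letters of a term does not change its weight. By moving letters to the right, we can thus write a product of two terms $u,v$ as a term of weight $w(u)\otimes w(v)$. Likewise the inverse of an expression $f$ with nonzero value can be written as a term of weight $\omega^{\omega^{c(f)}}$: put $f=f'g$, where $g$ is the final letter of a term of $f$. These operations keep the letters inside any subgroup that contained them.

It follows that every element of $\D$ is the value of an expression. It follows also that the sums of terms of weight at most $\alpha$ form a $\Q G$--subbimodule $M_\alpha$ of $\D$. We write
$$T_\alpha=M_\alpha/\Q G,\qquad T_{<\alpha}=\bigcup_{1\le\beta<\alpha}T_\beta .$$

Now let $L$ be a finitely generated subgroup of $G$, and $\phi\colon L\to\Z$ an epimorphism. Choose $t\in L$ with $\phi(t)=1$. By (D2), $\D_L$ is the Ore division ring of fractions of the skew Laurent polynomial ring $\D_{\ker\phi}[t^{\pm1}]$. So each $d\in\D_L$ has a Laurent expansion $\sum_{i\ge i_0}d_it^i$. We call $\pi_i(d)=d_it^i$ its \emph{component of degree $i$}. The maps $\pi_i$ preserve $\Q L$, and
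\begin{equation}\label{shift}
\pi_i(hd)=h\,\pi_{i-\phi(h)}(d)\qquad(h\in L).
\end{equation}

A term with letters in $L$ is \emph{pure} if all its letters, except possibly the final letter $g$, lie in $\ker\phi$. Its value is then concentrated in the single degree $\phi(g)$, which we call its \emph{degree}.

\begin{lemma}\label{impure}
Let $u$ be an impure term with letters in $L$. Then each component of $u$ is a finite sum of terms with letters in $L$ and weights less than $w(u)$.
\end{lemma}

\begin{proof}
We use induction on the construction of $u$. Let $f^{-1}$ be a factor of $u$ containing a letter outside $\ker\phi$. Either some term of $f$ is impure, or else all are pure and they have at least two different degrees, one of which is 0. In either case every component of $f$ has an expression of complexity less than $c(f)$. In the first case this follows from the inductive hypothesis, since weights are powers of $\omega$. In the second, each component omits a term of $f$.

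Let $a$ be the lowest nonzero component of $f$. Then
$$f^{-1}=\sum_{j\ge0}\bigl(-a^{-1}(f-a)\bigr)^ja^{-1},$$
so each component of $f^{-1}$ is a finite sum of products of $a^{-1}$ and components of $f$. All the terms involved have weight less than $\omega^{\omega^{c(f)}}$, and hence so do their products.

The remaining factors $f_j^{-1}$ of $u$ are concentrated in degree 0. On multiplying out, each component of $u$ becomes a finite sum of products in which no factor has gained weight and at least one has lost weight.
\end{proof}

\section{Construction of the splittings}\label{split}

In this section $G$ satisfies the hypotheses of Theorem \ref{fp}, and $\X$ is a fixed closed class.

Let $H\le G$ and $\theta\in H^2(H;\Q G)$. A subgroup of $H$ is \emph{$\theta$--null} if $\theta$ restricts to zero on it. We say that $\theta$ is \emph{negligible} if a subgroup $A\le H$ lies in $\X$ whenever all the $\theta$--null subgroups of $A$ do.

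\begin{lemma}\label{neg}
\begin{enumerate}
\item[(i)] Restrictions and finite sums of negligible classes are negligible.
\item[(ii)] A class is negligible if its restriction to every finitely generated subgroup is negligible.
\item[(iii)] If $H$ acts without inversion on a tree, and $\theta$ is negligible on every vertex stabiliser, then $\theta$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the statement about sums does not follow at once from the definitions. Let $\theta,\theta'$ be negligible, and suppose that the $(\theta+\theta')$--null subgroups of $A$ lie in $\X$. If $B\le A$ is $\theta$--null, then its $\theta'$--null subgroups lie in $\X$, so $B\in\X$. Hence $A\in\X$.
\end{proof}

Let $\partial\colon H^1(H;T_\alpha)\to H^2(H;\Q G)$ denote the connecting homomorphism.

\begin{theorem}\label{key}
For every $\alpha\ge1$, every $H\le G$ and every $\xi\in H^1(H;T_\alpha)$, the class $\partial\xi$ is negligible.
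\end{theorem}

The proof occupies the rest of this section. It alternates between splitting along the support of a cocycle, in the manner of Dunwoody's tracks \cite{D2}, and passing to the kernel of a map to $\Z$, as in Howie's towers \cite{H1}.

We argue by induction on $\alpha$. Since $T_1=0$, we may assume that $\alpha>1$ and that the theorem holds for smaller ordinals. On a finitely generated group, a crossed homomorphism to $T_{<\alpha}$ takes its values in some $T_\beta$ with $\beta<\alpha$. So by Lemma \ref{neg}(ii),
\begin{equation}\label{low}
\partial\xi\text{ is negligible whenever $\xi$ comes from }H^1(H;T_{<\alpha}).
\end{equation}

A \emph{system} $(H,X,z)$ consists of:
\begin{itemize}
\item a subgroup $H\le G$;
\item a connected, locally finite simplicial 2--complex $X$ with $H_1(X;\Z)=0$, on which $H$ acts freely, but not necessarily cocompactly;
\item an $H$--equivariant 1--cocycle $z$ on $X$ with values in $T_\alpha$.
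\end{itemize}
We require that the \emph{support} $S$, by which we mean the set of edges on which $z$ takes a value outside $T_{<\alpha}$, should consist of finitely many $H$--orbits.

Let $e$ be the number of these orbits. Choose an oriented edge in each, and write the value of $z$ on it as a sum of terms of weight at most $\alpha$. Let $m$ be the least possible total number of terms of weight $\alpha$. Clearly $m\ge e$.

Since $H_1(X)=0$, the sum of $z$ along an edge path from $x$ to $y$ depends only on $x$ and $y$; we denote it by $z(x,y)$. The crossed homomorphism $h\mapsto z(x,hx)$ defines a class $[z]\in H^1(H;T_\alpha)$, independent of $x$. Call the system \emph{bad} if $\partial[z]$ is not negligible.

If $H$ is finitely generated, then Theorem \ref{fp} provides a cocompact complex $X$ as above, and every class in $H^1(H;T_\alpha)$ is $[z]$ for some cocycle on $X$. By Lemma \ref{neg}(ii) it is therefore enough to show that no system is bad. Suppose otherwise, and call a bad system \emph{minimal} if the pair $(m,m-e)$ is lexicographically least. By (\ref{low}), it has $m\ge1$.

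Two edges of $S$ are \emph{adjacent} if they lie in a common triangle. This generates an equivalence relation on $S$. For each class $S_j$, let $Z_j$ be the connected subcomplex formed by its edges, the triangles containing them, and their faces. Call a system \emph{reduced} if:
\begin{itemize}
\item $S$ is a single class, with subcomplex $Z$ say; and
\item the value of $z$ on each edge of $X$ outside $S$ is a sum of values of $z$ on oriented edges of $Z$ outside $S$.
\end{itemize}
In a reduced system $H$ acts cocompactly on $Z$, and so is finitely generated.

\begin{lemma}\label{red}
Some minimal bad system is reduced.
\end{lemma}

\begin{proof}
Let $(H,X,z)$ be a minimal bad system, and let $X_0$ be the subcomplex of simplices that contain no edge of $S$. Every other simplex lies in exactly one $Z_j$. Form a bipartite graph $\Theta$ whose vertices are the $Z_j$ and the components of $X_0$, with an edge for each component of each $Z_j\cap X_0$. The Mayer--Vietoris sequence
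$$0=H_1(X)\to\bigoplus_jH_0(Z_j\cap X_0)\to H_0(X_0)\oplus\bigoplus_jH_0(Z_j)\to\Z\to0$$
shows that $\Theta$ is a tree. By Lemma \ref{neg}(iii), $\partial[z]$ fails to be negligible on the stabiliser $H'$ of some vertex of $\Theta$. On a component of $X_0$ the values of $z$ lie in $T_{<\alpha}$, so by (\ref{low}) this vertex is some $Z=Z_j$.

The components of $\Theta\setminus\{Z\}$, which we call \emph{branches}, correspond to the components of $Z\cap X_0$. Each vertex $x$ of $X$ lies in a component of $X_0$, and so determines a branch. Choose a vertex $\rho(x)$ in the corresponding component of $Z\cap X_0$, taking $\rho(x)=x$ if $x\in Z$. As the action is free, $\rho$ can be made $H'$--equivariant. Put
$$z'(x,y)=z(\rho(x),\rho(y)).$$
This is an $H'$--equivariant cocycle. It agrees with $z$ on $Z$, so $[z']$ is the restriction of $[z]$.

The two ends of an edge outside $S_j$ determine the same branch. Their images under $\rho$ are therefore joined by a path in $Z\cap X_0$. Hence $(H',X,z')$ is a reduced bad system with support $S_j$. Distinct $H'$--orbits in $S_j$ lie in distinct $H$--orbits, so $m$ has not increased, and if $m$ is unchanged then so is $e$. Thus the new system is minimal.
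\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Take a reduced minimal bad system $(H,X,z)$. Choose oriented representatives for the finitely many orbits of edges of $Z$, and expressions for the values of $z$ on them. We require all weights to be at most $\alpha$, with exactly $m$ terms of weight $\alpha$. These \emph{top terms} necessarily occur only on edges of $S$. Choose the system and the expressions so that the natural sum $c$ of their complexities is least.

Right multiplication by an element of $G$ preserves weights. It is also an automorphism of left modules, so does not change the $\partial[z]$--null subgroups. We may therefore assume that some top term has final letter 1.

Let $L$ be generated by $H$ and all the letters of the chosen expressions. It is finitely generated, and it is nontrivial since $z\ne0$. Choose an epimorphism $\phi\colon L\to\Z$, and put $N=H\cap\ker\phi$. Because the system is reduced, all the values of $z$ lie in $\D_L/\Q L$, which embeds in $\D/\Q G$ by (D2). So we have $N$--equivariant cocycles $z_i=\pi_i\circ z$ on $X$, for $i\in\Z$.

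By Lemma \ref{impure} and (\ref{shift}), the values of $z_i$ on edges outside $S$ lie in $T_{<\alpha}$. Moreover, for a representative edge $\epsilon\in S$ and $h\in H$,
\begin{equation}\label{top}
z_i(h\epsilon)\equiv h\sum u\pmod{T_{<\alpha}},
\end{equation}
where $u$ runs over the pure top terms of $z(\epsilon)$ of degree $i-\phi(h)$. The $N$--orbit of $h\epsilon$ is determined by $\epsilon$ and $\phi(h)$. Hence, for fixed $i$, each top term contributes to at most one $N$--orbit of edges. So $(N,X,z_i)$ is a system, with invariants $m_i$ and $e_i$ say, and $m_i\le m$.

At least one of these systems is bad. Indeed, $\partial[z]$ comes from $H^2(H;\Q L)$, and $\Q L=\bigoplus_i\pi_i(\Q L)$ as an $N$--module. Finitely generated subgroups of $N$ are of type $FP$, so on each of them $\partial[z]$ is the sum of finitely many of the $\partial[z_i]$. If these were all negligible, then $\partial[z]$ would be negligible on $N$, by Lemma \ref{neg}(i) and (ii). But $H$ acts through $\phi$ on a line, with vertex stabilisers $N$, so this would contradict Lemma \ref{neg}(iii).

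Fix $i$ such that $(N,X,z_i)$ is bad. By minimality, $m_i=m$ and $e_i\le e$. The first of these conditions forces every top term to be pure, and to contribute in (\ref{top}) to an edge in the support of $z_i$. Each $H$--orbit in $S$ thus contains at least one $N$--orbit of that support, and the second condition shows that it contains just one. Hence all the top terms of $z(\epsilon)$ have the same degree $d(\epsilon)$. Extend $d$ to $S$ by
$$d(h\epsilon)=d(\epsilon)+\phi(h).$$
Then, for every $j$, the support of $z_j$ is precisely $d^{-1}(j)$.

Since $z_j$ is a cocycle, no triangle has exactly one edge in $d^{-1}(j)$. A triangle has only three edges, so $d$ cannot take two different values on it. Adjacent edges therefore have the same degree, and as $S$ is a single class, $d$ is constant. It follows that $\phi(H)=0$, so $N=H$. The constant is 0, because some top term has final letter 1, and so $i=0$.

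Thus $(H,X,z_0)$ is a minimal bad system with support $S$, and it is reduced because $\pi_0$ is additive. We obtain expressions for its values from those of $z$ as follows. Keep the pure terms of degree 0, delete the other pure terms, and replace each impure term by the sum of lighter terms given by Lemma \ref{impure}. Since $\phi$ vanishes on $H$ but not on $L$, some letter lies outside $\ker\phi$. So at least one term is deleted or replaced, and $c$ strictly decreases. This contradiction completes the proof.
\end{proof}

\section{Completion of the proof}\label{finish}

\begin{theorem}\label{hier}
Let $K$ be a finite aspherical 2--complex whose fundamental group $G$ is locally indicable and has $b_2^{(2)}(G)=0$. Then $G$ belongs to every closed class $\X$.
\end{theorem}

\begin{proof}
Write $C_2=C_2(\tilde K;\Q)\cong(\Q G)^r$. The identity map of $C_2$ represents a class in $H^2(G;C_2)$, with coordinates $\theta_1,\dots,\theta_r\in H^2(G;\Q G)$. By (D1) the second boundary matrix of $\tilde K$ has rank $r$ over $\D$, so $H^2(G;\D)=0$. Hence each $\theta_j$ comes from $H^1(G;\D/\Q G)$, and indeed from some $H^1(G;T_\alpha)$, since $G$ is finitely generated. By Theorem \ref{key}, each $\theta_j$ is negligible.

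Suppose that all the $\theta_j$ vanish on a subgroup $A$. Then $C_2\to C_1(\tilde K;\Q)$ is split injective over $\Q A$, so $A$ has rational cohomological dimension at most 1. By Dunwoody's theorem \cite{D1}, $A$ acts on a tree with finite stabilisers. These are trivial, as $G$ is torsion-free, and so $A\in\X$.

Finally, suppose that every subgroup on which $\theta_1,\dots,\theta_j$ vanish lies in $\X$. Since $\theta_j$ is negligible, so does every subgroup on which $\theta_1,\dots,\theta_{j-1}$ vanish. By downward induction on $j$ we obtain $G\in\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition is clearly necessary. Conversely, the group $G$ of $k$ satisfies the hypotheses of Theorem \ref{hier}, by Theorem \ref{asph} and the equality $b_2^{(2)}(G)=b_1^{(2)}(G)$. Applying that theorem to the class of Corollary \ref{closed}, we find that $\Wh(G)=0$. The result now follows from Lemma \ref{thick}.
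\end{proof}

\section{Further remarks}\label{more}

The knots of Theorem \ref{main} have minimal Seifert manifolds. Call a group \emph{homologically coherent} if its finitely generated subgroups are of type $FP_2$. By \cite[Theorem 1.3]{JL}, a homologically coherent group that acts on a tree with coherent vertex stabilisers is coherent. So the groups whose homologically coherent subgroups are all coherent form a closed class. By Theorems \ref{fp} and \ref{hier}, every finitely generated HNN base of our group $G$ is therefore finitely presented. For $n\ge3$, Silver \cite{Si} has shown that a finitely presented base gives a minimal Seifert manifold.

Silver conjectured more generally that every finitely generated HNN base of a \emph{knot-like} group, one of deficiency 1 with infinite cyclic abelianisation, is finitely presented; see \cite{H3}. In that generality the statement is false. Let $H$ be a perfect group given by a balanced $C'(1/6)$ presentation with long relators. Then $H$ is virtually special \cite{Ws,A}, and $b_2^{(2)}(H)\ge\chi(H)=1$. A finitely generated, coherent, virtually special group of cohomological dimension 2 has $b_2^{(2)}=0$ \cite{FLS}. So $H$ has a finitely generated subgroup $A$ that is not finitely presented. The knot-like group $H*\langle t\rangle$ is an HNN extension of the base $H*t^{-1}At$, which is finitely generated but not finitely presented.

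When $n=2$, the proof of Lemma \ref{thick} still gives a smooth $s$--cobordism between $\partial W$ and $\partial W'$. But this has dimension 5, and we cannot conclude that it is a product. For $n\ge3$, the $L^2$--hypothesis was used only through Theorem \ref{fp} and the vanishing of $H^2(G;\D)$. The classification of all ribbon $n$--knots with $n\ge3$ would thus follow from the next statement.

\begin{conj}
The group of every labelled oriented tree has zero first $L^2$--Betti number.
\end{conj}

\begin{thebibliography}{99}

\bibitem{A} I Agol, \emph{The virtual Haken conjecture}, with an appendix by I Agol, D Groves and J Manning, Doc. Math. 18 (2013) 1045--1087.

\bibitem{AGH} B Antieau, D Gepner, J Heller, \emph{$K$--theoretic obstructions to bounded $t$--structures}, Invent. Math. 216 (2019) 241--300.

\bibitem{C} A Conway, \emph{Homotopy ribbon discs with a fixed group}, arXiv:2201.04465.

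\bibitem{DHS} W Dicks, D Herbera, J S\'anchez, \emph{On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra 32 (2004) 1127--1149.

\bibitem{DL} W Dicks, P\,A Linnell, \emph{$L^2$--Betti numbers of one-relator groups}, Math. Ann. 337 (2007) 855--874.

\bibitem{D1} M\,J Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979) 193--215.

\bibitem{D2} M\,J Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985) 449--457.

\bibitem{FH} F\,T Farrell, W-C Hsiang, \emph{A formula for $K_1R_\alpha[T]$}, Proc. Sympos. Pure Math. 17 (1970) 192--218.

\bibitem{FLS} S\,P Fisher, M Linton, P S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem{HRS} D Happel, I Reiten, S\,O Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996).

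\bibitem{H1} J Howie, \emph{On pairs of 2--complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981) 165--174.

\bibitem{H2} J Howie, \emph{On the asphericity of ribbon disc complements}, Trans. Amer. Math. Soc. 289 (1985) 281--302.

\bibitem{H3} J Howie, \emph{Minimal Seifert manifolds for higher ribbon knots}, Geom. Topol. Monogr. 1 (1998) 261--293.

\bibitem{JL} A Jaikin-Zapirain, M Linton, \emph{On the coherence of one-relator groups and their group algebras}, arXiv:2303.05976.

\bibitem{JLA} A Jaikin-Zapirain, D L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020) 1741--1793.

\bibitem{Le} J Levine, \emph{Unknotting spheres in codimension two}, Topology 4 (1965) 9--16.

\bibitem{Lu} W L\"uck, \emph{$L^2$--invariants: theory and applications to geometry and $K$--theory}, Springer (2002).

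\bibitem{N} A Neeman, \emph{The connection between the $K$--theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992) 547--566.

\bibitem{RW} A Ranicki, M Weiss, \emph{Chain complexes and assembly}, Math. Z. 204 (1990) 157--185.

\bibitem{Si} D\,S Silver, \emph{On the existence of minimal Seifert manifolds}, Math. Proc. Cambridge Philos. Soc. 114 (1993) 103--109.

\bibitem{Su} A\,I Suciu, \emph{Infinitely many ribbon knots with the same fundamental group}, Math. Proc. Cambridge Philos. Soc. 98 (1985) 481--492.

\bibitem{W1} F Waldhausen, \emph{On irreducible 3--manifolds which are sufficiently large}, Ann. of Math. 87 (1968) 56--88.

\bibitem{W2} F Waldhausen, \emph{Algebraic $K$--theory of generalized free products}, Ann. of Math. 108 (1978) 135--256.

\bibitem{Wa} C\,T\,C Wall, \emph{Classification problems in differential topology IV: Thickenings}, Topology 5 (1966) 73--94.

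\bibitem{We} C\,A Weibel, \emph{The $K$--book}, Grad. Stud. Math. 145, Amer. Math. Soc. (2013).

\bibitem{Wi} B\,K Winter, \emph{Ribbon $n$--knots with isomorphic quandles}, arXiv:1702.00086.

\bibitem{Ws} D\,T Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004) 150--214.

\bibitem{Wh} \emph{On the Whitehead asphericity conjecture}, preprint (2026), arXiv:2612.22493.

\end{thebibliography}

\end{document}
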